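\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathbb I}
\newcommand{\TT}{\mathbb T}
\newcommand{\hF}{\mathcal F}
\newcommand{\hG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\X}{\mathfrak X}
\newcommand{\rb}{\bar\rho}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sel}{\mathrm{Sel}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
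\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{An exact formula for the congruence ideal of a $p$-adic family of Yoshida lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\hF$ and $\hG$ be Hida families admitting a Yoshida lift. Hsieh and Palvannan showed that the congruence ideal of the lift divides the characteristic ideal of a non-primitive Rankin--Selberg Selmer group. We prove the opposite divisibility, under a Taylor--Wiles condition on the residual representations and for sufficiently divisible tame level. More precisely, the congruence ideal is principal, non-zero, and equal to the Fitting ideal of the dual of the Selmer group. We also prove their rigidity theorem for Hida families through Yoshida lifts with no assumption on Selmer groups or on residual representations.
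\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A congruence between a functorial lift and a form which is not a lift produces an extension of Galois representations. This principle, due to Ribet, bounds a Selmer group from below by a congruence ideal. The opposite bound says that congruences account for the whole Selmer group, and it is a modularity statement. For families of CM forms the lower bound appears in the work of Hida--Tilouine \cite{HT}, and Hida \cite{Hi06} later obtained equality from an $R=\TT$ theorem.

Congruences for Yoshida lifts of fixed weight were studied in \cite{AK,BDS,LO}. Hsieh and Palvannan \cite{HP} treat two-variable families. They show that the only Hida family through a classical Yoshida lift is the expected one, assuming the finiteness of a Selmer group and three residual hypotheses. They then prove the lower bound for the Selmer group. We remove these four assumptions from their first theorem, and we turn their lower bound into an equality.

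The difficulty is that the residual representation is reducible, and that the reducible deformations fill up whole components of the deformation space. The $R=\TT$ theorems of Berger--Klosin \cite{BK} in this setting take a bound for the Selmer group by the congruence module as an input. Those of Thorne \cite{Th15} and Allen--Newton--Thorne \cite{ANT} impose a Steinberg condition, which excludes the Yoshida components. The recent results of Deo--Palvannan \cite{DP} concern residual representations induced from a real quadratic field, and those of Dotto--Thorne \cite{DT} concern rank two.

\subsection{Hida families and the Rankin--Selberg Selmer group}
We keep the conventions of \cite{HP}. Let $p$ be an odd prime and $\varepsilon$ the cyclotomic character. Let $E/\Q_p$ be a finite extension with integers $\OO$, uniformizer $\varpi$ and residue field $k$. We enlarge $E$ whenever convenient.

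Let $\hF,\hG$ be primitive cuspidal Hida families with normal coefficient rings $\II_\hF,\II_\hG$, and let $\II$ be the normalization of the domain $\II_\hF\widehat\otimes_\OO\II_\hG$. Write $\det\rho_\hF=\chi_\hF\varepsilon^{-1}\kappa_\hF$, where $\kappa_\hF$ is the tautological character, and similarly for $\hG$. Put $\rho'_\hG=\rho_\hG\otimes\sqrt{\kappa_\hF/\kappa_\hG}$. Two hypotheses ensure that Yoshida lifts exist.
\begin{description}
\item[\textsc{(Yos-Neb)}] $\chi_\hF=\chi_\hG$.
\item[\textsc{(Yos-disc)}] At some prime $\ell_0\ne p$, the classical members of both families are discrete series.
\end{description}
Let $\rb=\rb_\hF\oplus\rb_\hG$ and $W_0=\Hom(\rb_\hF,\rb_\hG)$, and let $\Q(W_0)$ be the splitting field of $W_0$. Theorems \ref{T2} and \ref{T3} use two more hypotheses, the first of which is from \cite{HP}.
\begin{description}
\item[\textsc{($p$-Dist-GSp4)}] The four characters in the semisimplification of $\rb|_{G_{\Q_p}}$ are distinct.
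\item[\textsc{(TW)}] We have $p\ge5$, and the following hold.
\begin{enumerate}
\item[(a)] $W_0$ is absolutely irreducible over $\Q(\mu_{p^\infty})$, the field $\Q(W_0)$ does not contain $\mu_p$, and $H^1(\Gal(\Q(W_0)/\Q),W_0)=0$.
\item[(b)] For each absolutely irreducible constituent $V$ of $\ad\rb_\hF\oplus\ad\rb_\hG$, some element of $G_{\Q(\mu_p)}$ fixes a non-zero vector of $V$ and has four distinct eigenvalues on $\rb$.
\end{enumerate}
\end{description}
Condition \textsc{(TW)} implies the hypotheses \textsc{(Irr)} and \textsc{(Mult-Free)} of \cite{HP}, namely that $\rb_\hF,\rb_\hG$ are irreducible and non-isomorphic. It holds if $p\geq5$ and the image of $\rb$ contains $\SL_2(\mathbb F_p)\times\SL_2(\mathbb F_p)$ (Lemma \ref{L:big}).

Let $\Sigma_0$ be a finite set of primes different from $p$ containing those which divide the tame conductors. Put $S=\Sigma_0\cup\{p,\infty\}$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$. Under the hypotheses above, $\cW=\Hom_\II(\rho_\hF,\rho'_\hG)$ is free of rank four over $\II$. Let $\cW^+$ consist of the maps which kill the ordinary line of $\rho_\hF$. The non-primitive Selmer group of \cite{HP} is
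\[
\Sel=\ker\big(H^1(G_S,\cW\otimes\II^\vee)\to H^1(I_p,\cW/\cW^+\otimes\II^\vee)\big),
\]
where $\vee$ denotes the Pontryagin dual.

\subsection{Rigidity: Theorem \ref{T1}}
Call a pair $(f,g)$ of classical specializations of $(\hF,\hG)$ \emph{admissible} if both come from newforms of level prime to $p$ and their weights satisfy $k_f>k_g\ge2$ and $k_f\equiv k_g \pmod{2(p-1)}$. Its holomorphic Yoshida lifts have weight
\[
(k_1,k_2)=\big(\tfrac12(k_f+k_g),\ \tfrac12(k_f-k_g)+2\big),
\]
so $k_1\ge k_2>3$. This formula makes $\II$ a finite algebra over the two-variable weight algebra $\Lambda$ of $\GSp_4$.

Fix an admissible pair $(f_0,g_0)$. Let $N$ be an integer, with $\Sigma_0$ as its set of prime divisors, such that one of the holomorphic Yoshida lifts of $(f_0,g_0)$ has a $\Gamma(N)$-fixed vector. Let $\TT$ be the corresponding local component of the ordinary cuspidal $\Lambda$-adic Hecke algebra of level $\Gamma(N)$.

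\begin{Theorem}\label{T1}
Suppose that \textsc{(Yos-Neb)} and \textsc{(Yos-disc)} hold.
\begin{enumerate}
\item $\TT$ is \'etale over $\Lambda$ at the Yoshida lift of $(f_0,g_0)$. In particular, exactly one minimal prime $\eta$ lies below this point.
\item The normalization of $\TT/\eta$ is $\II$, and the resulting map $\lambda:\TT\to\II$ is the Hecke eigensystem of $\rho_\hF\oplus\rho'_\hG$.
\end{enumerate}
\end{Theorem}

This gives the conclusions of \cite[Theorem 1]{HP} without the hypotheses \textsc{(Tor)}, \textsc{(Irr)}, \textsc{(Mult-Free)} and \textsc{($p$-Dist-GSp4)}.

\subsection{The congruence ideal and the Selmer group: Theorems \ref{T2} and \ref{T3}}
Let $\TT^{\rm st}$ be the image of $\TT$ in the product of those branches which are not families of Yoshida lifts. The \emph{congruence ideal} is $\CC=\lambda(\ker(\TT\to\TT^{\rm st}))\,\II$.

\begin{Theorem}\label{T2}
Suppose that \textsc{(Yos-Neb)}, \textsc{(Yos-disc)}, \textsc{($p$-Dist-GSp4)} and \textsc{(TW)} hold. There is an integer $N_0$, supported on $\Sigma_0$, such that whenever $N_0\mid N$ we have
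\[
\CC=\Fitt_\II(\Sel^\vee),
\]
and this ideal is principal and non-zero. In particular, $\Sel^\vee$ is torsion,
\[
\Div(\Sel^\vee)=\Div(\CC),
\]
and $\TT^{\rm st}\ne0$ if and only if $\Sel\ne0$.
\end{Theorem}

The inequality $\Div(\Sel^\vee)\ge\Div(\CC)$ is \cite[Theorem 2]{HP}. Our equality includes the primes above $p$, and there is no minimality condition at $\Sigma_0$. We have not been able to remove \textsc{(TW)} from the new direction, and we prove nothing about $p$-adic $L$-functions. The theorem does show that the lower bound for $\Div(\CC)$ expected in \cite{HP} is equivalent to one half of the two-variable main conjecture.

In \S\ref{S:def} we define the ordinary deformation ring $R$ of $\rb$. It has an involution, whose fixed ring we denote by $R^+$, and an ideal $I$ cutting out the reducible locus.

\begin{Theorem}\label{T3}
Under the hypotheses of Theorem \ref{T2}, $R$ is a reduced complete intersection, finite and free over $\Lambda$. If $N_0\mid N$, then $\TT^{\rm st}\cong(R/\Ann_RI)^+$.
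\end{Theorem}

The usual Taylor--Wiles argument fails here, because an element with four distinct eigenvalues has no invariants on $W_0$. Taylor--Wiles primes therefore cannot kill the dual Selmer group of $W_0$. Our remedy is to deform the patched ring to the normal cone of its reducible locus. At a non-zero normal vector the adjoint representation is replaced by a non-split extension, and Taylor--Wiles primes do kill the dual Selmer group of this extension.

We combine this with Taylor's Ihara avoidance \cite{Ta}, Scholze's ultrafilter patching \cite{Sc}, the involution of \cite{Th15,ANT}, and a level raising theorem of Anastassiades--Thorne \cite{AT}. The idea of deducing \'etaleness from automorphic multiplicities is taken from Chenevier \cite{Ch}. The passage from Theorem \ref{T3} to Theorem \ref{T2} is modelled on \cite{Hi06}. As in \cite{HP}, the endoscopic classification is used as a black box.

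\section{Hecke algebras and automorphic representations for $\GSp_4$}

\subsection{Hida theory}\label{S:hida}
The following facts are recalled in \cite[\S\S2--4]{HP}. Let $\cH$ be the abstract Hecke algebra over $\Lambda$, generated by the spherical operators outside $S$ and by the two operators $U_{\mathcal P},U_{\mathcal Q}$ at $p$. It acts through a reduced quotient on a finite free $\Lambda$-module $\mathbf S$. The fibre of $\mathbf S$ at a weight $k_1\ge k_2>3$ is the space of ordinary cusp forms of that weight, of level $\Gamma(N)$ and Iwahori level at $p$. All weights are taken in our fixed class modulo $p-1$.

Call a weight \emph{regular} if $k_1>k_2>3$. Regular weights are Zariski dense. An ordinary eigenform of regular weight has a $\GSp_4$-valued Galois representation, whose restriction to $G_{\Q_p}$ stabilizes a full flag. The graded characters $\psi_1,\dots,\psi_4$, starting with the line, restrict to inertia as
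\begin{equation}\label{E:ord}
\varepsilon^{k_1+k_2-3},\quad\varepsilon^{k_1-1},\quad\varepsilon^{k_2-2},\quad1 .
\end{equation}
The eigenvalues of $U_{\mathcal P}$ and $U_{\mathcal Q}$ are the values of $\psi_4$ and $\psi_3\psi_4$ at a Frobenius element which fixes $\mu_{p^\infty}$. Using this rule at $p$, and the characteristic polynomial and similitude of Frobenius outside $S$, we attach to $\rho_\hF\oplus\rho'_\hG$ a homomorphism $\lambda:\cH\to\II$.

\subsection{Multiplicities of Yoshida lifts}

\begin{proposition}\label{P:mult}
For an admissible pair $(f,g)$, let $m(f,g)$ be the dimension of the generalized eigenspace of $\lambda_{f,g}$, the specialization of $\lambda$, in the corresponding fibre of $\mathbf S$ over $\overline\Q_p$. Then $m(f,g)$ is independent of $(f,g)$.
\end{proposition}

\begin{proof}
The representations which contribute lie in the global packet of $(f,g)$. The local packet at $\ell$ has two members $\Pi_\ell^\pm$ if both forms are discrete series at $\ell$. Otherwise it has one member $\Pi^+_\ell$, and we put $\Pi_\ell^-=0$. A member of the global packet which is holomorphic at infinity has multiplicity one if the product of its signs at the finite places is $-1$, and multiplicity zero otherwise; see \cite[Theorem 5.2]{We} and \cite{GeT}.

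The component at $p$ is an unramified principal series. Its Satake parameters have the four distinct valuations given by \eqref{E:ord}, so the ordinary part of its Iwahori invariants is a line. Hence
\[
m(f,g)=\sum_{\prod e_\ell=-1}\ \prod_{\ell\mid N}\dim(\Pi_\ell^{e_\ell})^{\Gamma(N)_\ell}.
\]
It suffices to show that the restriction of $\Pi_\ell^\pm$ to $\GSp_4(\mathbb Z_\ell)$ is independent of $(f,g)$. Recall that the inertial type at $\ell$ is constant in a Hida family, as is the property of being principal series, special or supercuspidal \cite[Lemma 2.14]{FO}.

Suppose that one of the two local components is a principal series $\pi(\mu_1,\mu_2)$, and let $\pi'$ be the other, twisted to have the same central character. Then $\Pi_\ell^+$ is the representation $\mu_1^{-1}\pi'\rtimes\mu_1$ induced from the Siegel parabolic. This induction is irreducible by temperedness; it has type I, IIa or X in \cite[Tables A.1, A.7]{RS}. By the Iwasawa decomposition, its restriction to $\GSp_4(\mathbb Z_\ell)$ depends only on $\mu_1|_{\mathbb Z_\ell^\times}$ and $\pi'|_{\GL_2(\mathbb Z_\ell)}$, which are constant.

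Suppose that both are discrete series. The classical specializations of $\rho_\hF\otimes\kappa_\hF^{-1/2}$ at $\ell$ are discrete parameters with fixed inertial type and determinant, so they lie in a finite set. As $\II_\hF$ is a domain, their traces are constant, and hence so are the parameters. The same holds for $\hG$. Thus the parameter of $\rho_\hF\oplus\rho'_\hG$ at $\ell$ is the twist of a fixed parameter by the unramified character $\kappa_\hF^{1/2}$. Each $\Pi_\ell^\pm$ is therefore an unramified twist of a fixed representation.
\end{proof}

\subsection{Descent from $\GL_4$}

\begin{lemma}\label{L:descent}
Consider a set of irreducible representations $G_S\to\GSp_4(\overline\Q_p)$ with odd similitude, each ordinary of regular weight and attached to a cuspidal automorphic representation of $\GL_4$. Suppose that for each $\ell\in\Sigma_0$ their restrictions to $I_\ell$ have finitely many semisimplifications. Then there is $N_0$, supported on $\Sigma_0$, such that all their eigensystems occur in $\mathbf S$ when $N_0\mid N$.
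\end{lemma}

\begin{proof}
Since the similitude is odd, the automorphic representations are of symplectic type. By \cite[Theorem 7.4.1]{GeT}, each is the transfer of a cuspidal representation $\Pi$ of $\GSp_4$ which is holomorphic at infinity. The exponents in \eqref{E:ord} differ by at least $2$, so the Galois representation is crystalline. Thus $\Pi_p$ is unramified and ordinary.

At $\ell\in\Sigma_0$, the local correspondence \cite{GT} has finite fibres and is compatible with twisting and with supercuspidal supports. Hence the $\Pi_\ell$ lie in finitely many Bernstein components. They therefore all have fixed vectors under a single principal congruence subgroup.
\end{proof}

\section{Deformation rings and the reducible locus}\label{S:def}
In this section and the next, the hypotheses of Theorem \ref{T2} are in force.

\subsection{The involution}
Regard $\rb$ as a $\GSp_4(k)$-valued representation whose two summands are orthogonal. It commutes with $z=\mathrm{diag}(1,1,-1,-1)$. Give $\rb|_{G_{\Q_p}}$ the flag
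\[
\mathrm{Fil}^+\rb_\hF\ \subset\ \mathrm{Fil}^+\rb_\hF\oplus\mathrm{Fil}^+\rb_\hG\ \subset\ \mathrm{Fil}^+\rb_\hF\oplus\rb_\hG ,
\]
where $\mathrm{Fil}^+$ denotes the ordinary line. Let $R$ represent the deformations of $\rb:G_S\to\GSp_4(k)$ for which this flag lifts to a $G_{\Q_p}$-stable symplectic flag with $\psi_4$ unramified. The lifted flag is unique by \textsc{($p$-Dist-GSp4)}. We do not fix the similitude $\nu$. The inertial characters make $R$ a $\Lambda$-algebra, normalized by \eqref{E:ord}.

Conjugation by $z$ defines an involution of $R$. Write $R=R^+\oplus R^-$ for the even and odd parts, and put $I=R^-R$. The liftings in the universal class form a homogeneous space under a pro-$p$ group. As $p$ is odd, we may choose one which is \emph{equivariant}, meaning that its diagonal blocks have even entries and its off-diagonal blocks have odd entries. Then $R/I$ represents the block diagonal deformations, and
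\begin{equation}\label{E:split}
R/I^2=R/I\oplus I/I^2
\end{equation}
is the decomposition of $R/I^2$ into even and odd parts. The dual of $I/\m I$ is the odd part of the tangent space.

Let $y:R\to V$ be a local homomorphism to a complete discrete valuation ring with residue field $k$, and suppose that $y(I)V=t_0V\ne0$. The \emph{direction} of $y$ is the non-zero odd tangent vector
\[
I/\m I\to k,\qquad a\mapsto y(a)/t_0 \bmod\m_V .
\]
It is defined up to a scalar. We use the same notation and terms for the other deformation rings below. If the direction of $y$ has non-zero pullback under an equivariant map $R'\to R$, this pullback is the direction of $R'\to V$.

\begin{lemma}\label{L:trace}
\begin{enumerate}
\item The representation at a $\overline\Q_p$-point $y$ of $R$ is reducible if and only if $y(I)=0$.
\item A representation $G_S\to\GSp_4(\overline\Q_p)$ whose residual semisimplification and similitude are those of $\rb$ is conjugate to a lifting of $\rb$.
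\item $R^+$ is topologically generated over $\Lambda$ by the traces and similitudes of the universal deformation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A proper non-zero saturated stable sublattice reduces to $\rb_\hF$ or $\rb_\hG$. It is therefore non-degenerate and splits off. The converse is clear.

(2) After extending scalars there is a self-dual stable lattice. An irreducible subrepresentation of its reduction cannot be isotropic, since the quotient would then be isomorphic to it. So the reduction is the orthogonal sum $\rb$.

(3) We follow \cite[Proposition 3.2]{ANT}. Let $P\subset R^+$ be the closed subalgebra in question, and let $\mathcal A\subset M_4(R)$ be the closed $P$-span of the image of $G_S$. It is stable under the symplectic adjoint, and its quotient by the radical is $M_2(k)\times M_2(k)$. Lift the two central idempotents to self-adjoint orthogonal idempotents \cite[Lemma 1.8.2]{BC}, and lift the matrix units of each factor. Apply these matrix units to the first and third standard basis vectors, and rescale each half of the resulting basis by an even unit to make it symplectic. The lifting is still equivariant in the new basis.

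The entries of the diagonal blocks are now traces of elements of $\mathcal A$. So is the product of any upper right entry with any lower left entry. The adjoint exchanges the two off-diagonal blocks, so their entries span a closed $P$-module $\mathcal B\subset R^-$ with $\mathcal B^2\subset P$. The universal deformation is defined over the subring $P\oplus\mathcal B$, which must therefore be $R$.
\end{proof}

\subsection{Presentations and the Selmer group}

\begin{lemma}\label{L:pres}
Each of $R$ and $R/I$ is a quotient of $\OO[[X_1,\dots,X_{n+2}]]$ by $n$ elements, for some $n$. Moreover, $R/I$ is finite over $\Lambda$, and at each of its points of regular weight both summands are Tate twists of ordinary modular representations.
\end{lemma}

\begin{proof}
Let $\g$ be the Lie algebra of $\GSp_4$, respectively of its block diagonal subgroup, and let $\mathfrak b\subset\g$ be the stabilizer of the flag. First drop the condition that $\psi_4$ be unramified. The tangent and obstruction spaces are then $H^1$ and $H^2$ of the mapping fibre of
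\[
R\Gamma(G_S,\g)\to R\Gamma(\Q_p,\g/\mathfrak b);
\]
compare \cite{Ti}. This complex has $h^0=1$. It has $h^3=0$ by Poitou--Tate duality, since $H^0(\Q,\g^*(1))=0$ by \textsc{(TW)}(a). The Euler characteristic formulas give
\[
h^1-h^2=1+\dim\g^{c=-1}-\dim\g/\mathfrak b,
\]
where $c$ is complex conjugation. This is $1+6-4$, respectively $1+4-2$. The condition on $\psi_4$ is one further equation.

After twisting the second summand by a $\Lambda$-valued character, we see that $R/I$ is a quotient of the completed tensor product of the ordinary deformation rings of $\rb_\hF$ and $\rb_\hG$. These residual representations are modular, $p$-distinguished and absolutely irreducible over $\Q(\mu_p)$. By \cite{Wi,Di96,SW}, the two rings are finite over their weight algebras and their points of weight at least two are modular.
\end{proof}

The representation $\rho_\hF\oplus\rho'_\hG$ defines a map $R/I\to\II$, which we also denote by $\lambda$.

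\begin{lemma}\label{L:sel}
We have $\Sel^\vee\cong I/I^2\otimes_{R/I}\II$.
\end{lemma}

\begin{proof}
Let $D$ be an $\II$-module of finite length. By \eqref{E:split}, $\Hom_R(I/I^2,D)$ is the set of equivariant lifts of $\lambda$ to the ring $\II\oplus D$, where $D$ is odd and of square zero. These correspond to the classes in $H^1(G_S,\cW\otimes D)$ for which the flag lifts, that is, to the classes which die in $H^1(\Q_p,\cW/\cW^+\otimes D)$. By \textsc{($p$-Dist-GSp4)}, the module $\cW/\cW^+\otimes D$ has no $G_{\Q_p}$-invariants, so its $H^1$ injects into the cohomology of inertia. Now let $D$ run over the finite submodules of $\II^\vee$.
\end{proof}

\section{Patching along the normal cone of the reducible locus}

\subsection{Transfer to a CM field}
Let $K_0$ be the field cut out by $\rb$ and $\mu_p$. Fix an imaginary quadratic field $K\not\subset K_0$ in which $p$ splits, with quadratic character $\omega_K$. Put $\nu_0=\det\rho_{f_0}$. Choose a de Rham character $\theta_0$ of $G_K$ with $\theta_0\theta_0^c=(\nu_0\varepsilon^3)^{-1}$ \cite[Lemma A.2.5]{BLGGT}.

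Let $\mathscr G_4=(\GL_4\times\GL_1)\rtimes\mathbb Z/2$ be the group of \cite[\S2.1]{CHT}. If $\rho$ is a lifting of $\rb$ with symplectic form $(\ ,\ )$, then the pairing $(u,\rho(c)u')$ is symmetric. By \cite[Lemma 2.1.1]{CHT}, it extends
\[
\rho|_{G_K}\otimes\theta_0\sqrt{\nu_0/\nu}
\]
to a homomorphism $G_\Q\to\mathscr G_4$ with multiplier $\varepsilon^{-3}$. We call this homomorphism, or any restriction of it, the \emph{transfer} of $\rho$. Transfer commutes with conjugation by $z$.

Let $\bar r$ be the transfer of $\rb$. The block diagonal and off-diagonal parts of $\ad\bar r=\mathfrak{gl}_4$ are
\[
\h=\ad^0\rb_\hF\oplus\ad^0\rb_\hG\oplus\omega_K\oplus\omega_K,\qquad W=W_0\oplus(W_0\otimes\omega_K).
\]
Here $W_0=W\cap\mathfrak{sp}_4$, and the bracket with $z\in\h$ exchanges the two summands of $W$.

For the rest of this section we fix a CM field $F$, with totally real subfield $F^+$ of degree $d$, and a finite set $T$ of finite places of $F^+$, subject to the following conditions.
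\begin{enumerate}
\item[(F1)] $F$ is obtained from $K$ by a tower of cyclic CM extensions and is linearly disjoint from $K_0$ over $\Q$. The extension $F/F^+$ is unramified at all finite places.
\item[(F2)] $T$ contains the finite places above $S$ and above the primes where $\theta_0$ ramifies. Each $v\in T$ splits in $F$, and $\bar r|_{G_{F_v}}$ is trivial. If $v\nmid p$, its residue cardinality $q_v$ is $1$ modulo $p$. If $v\mid p$, then $[F_v:\Q_p]>7$.
\end{enumerate}
We identify each split place with a chosen place of $F$ above it. Write $G_T$ for the Galois group of $F^+$ with ramification restricted to $T$ and infinity. Let $H^1_T(W)\subset H^1(G_T,W)$ be the space of classes which are trivial at every $v\in T$.

\subsection{Deformation rings and Hida modules for unitary groups}
A \emph{type} $\chi$ assigns to each $v\in T$ four characters $\chi_{v,i}$ of $\mu_{p^\infty}(F_v)$. It is \emph{unipotent} if they are trivial for all $v\nmid p$. It is \emph{generic} if they are distinct for each $v\nmid p$. Generic types exist because $p\ge5$.

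For $v\nmid p$, let $L_v^\chi$ classify the liftings of $\bar r|_{G_{F_v}}$ on which inertia has characteristic polynomial $\prod_i(X-\chi_{v,i})$. For $v\mid p$, let $L^\chi_v$ be the quotient of the ordinary lifting ring of \cite[\S3.3.2]{Th15} by the minimal prime of the weight algebra defined by $\chi_v$. Its points with values in a domain are liftings together with four inertial characters, these being the graded pieces of a stable flag over an algebraic closure of the fraction field.

Put $L^\chi=\widehat\bigotimes_{v\in T}L_v^\chi$. It is an algebra over a weight algebra $\Lambda_F^\chi$, which is a power series ring over $\OO$ in $4d$ variables. We use the following facts from \cite[\S3]{Ta}, \cite[\S\S3.3.2--3.3.3]{Th15} and \cite[Lemma 3.3]{BLGHT}.
\begin{enumerate}
\item[(L1)] $L^\chi$ is equidimensional of dimension $1+16|T|+10d$, and $L^\chi/\varpi$ is independent of $\chi$.
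\item[(L2)] If $\chi$ is generic, then $\Spec L^\chi$ is irreducible.
\item[(L3)] If $\chi$ is unipotent, then each irreducible component of $\Spec L^\chi$ contains a point of characteristic $p$ which lies on no other component.
\end{enumerate}
Conjugation by $z$ acts on $L^\chi$. Its odd elements generate the ideal $I_L$ of off-diagonal entries.

A \emph{Taylor--Wiles set} $Q$ is a finite set of split places $v\notin T$ such that $q_v\equiv1\pmod p$ and $\bar r(\mathrm{Frob}_v)$ has four distinct eigenvalues, which we order. Let $R_Q^\chi$ represent the deformations of $\bar r$ with multiplier $\varepsilon^{-3}$ which are unramified outside $T\cup Q$ and of type $\chi$ at $T$. Choose an equivariant universal lifting over the ring without local conditions. It gives equivariant maps $L^\chi\to R_Q^\chi$ whose reductions modulo $\varpi$ are independent of $\chi$.

At $v\in Q$ every lifting is a sum of characters. So $(R_Q^\chi)^+$ is an algebra over the group ring of $\Delta_Q=\prod_{v\in Q}\mu_{p^\infty}(F_v)^4$. Also $H^1(F_v,W)=0$, so the odd tangent space does not depend on $Q$.

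Let $U_n$ be the definite unitary group of the standard hermitian form on $F^n$, for $n=2,4$. It is quasi-split at all finite places. By \textsc{(TW)}(a) there is a split place $v_1$, of large residue characteristic, with $\bar r(\mathrm{Frob}_{v_1})$ scalar and $q_{v_1}\not\equiv1\pmod p$. All liftings are unramified at $v_1$. We use principal congruence level there, which makes our level subgroups sufficiently small.

At $v\in T$ prime to $p$ we use Iwahori level with character $\chi_v$. At $v\in Q$ we use the kernel of the map from the Iwahori subgroup onto $\mu_{p^\infty}(F_v)^4$. At the remaining places away from $p$ the level is hyperspecial. Take the Pontryagin dual of the ordinary $E/\OO$-valued automorphic forms on $U_4$ of this tame level. Localize it at $\bar r$ and at the chosen orderings, and extend scalars to $\Lambda^\chi_F$. Call the result $M_Q^\chi$.

\begin{proposition}\label{P:hida}
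\begin{enumerate}
\item $M_Q^\chi$ is finite free over $\Lambda_F^\chi[\Delta_Q]$, with $\Delta_Q$-coinvariants $M^\chi_\emptyset$. Its fibres at arithmetic weights are dual to spaces of classical ordinary forms.
\item $(R_Q^\chi)^+$ acts on $M_Q^\chi$, compatibly with the Hecke operators and with $\Lambda_F^\chi[\Delta_Q]$. With this action, $M_Q^\chi/\varpi$ is independent of $\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is Hida theory \cite[\S2]{Ge} together with the local comparison of Iwahori and hyperspecial level at $Q$ \cite[\S5]{KT}. Neither uses irreducibility of $\bar r$.

For (2), the Hecke algebra is reduced and its classical points are dense. Since $W_0$ is irreducible, the base change \cite{La} of a classical point is either cuspidal or a sum of two conjugate self-dual cuspidal representations of $\GL_2$. Its Galois representation extends to $\mathscr G_4$ with multiplier $\varepsilon^{-3}$ by \cite{BC11}. As in Lemma \ref{L:trace}(2), it is conjugate to a lifting of $\bar r$ \cite[Lemmas 2.1.5, 2.1.7]{CHT}. By local-global compatibility it defines a point of $R_Q^\chi$, compatibly with $\Lambda_F^\chi[\Delta_Q]$.

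The ring $(R_Q^\chi)^+$ is topologically generated over $\Lambda_F^\chi$ by the coefficients of characteristic polynomials of Frobenius elements \cite[Proposition 3.2]{ANT}. So its image in the product over all classical points lies in the Hecke algebra. The same description shows that the evident Hecke-equivariant identifications modulo $\varpi$ respect the action.
\end{proof}

We say that a point of $R_Q^\chi$ \emph{lies in the support} if its restriction to the even subring lies in the support of $M_Q^\chi$.

We also need the following case of the multiplicity formula for generic parameters \cite[Theorems 1.7.1, 5.0.5]{KMSW}; compare \cite[\S3]{AT}.
\begin{enumerate}
\item[(M)] Let $\pi_1,\pi_2$ be conjugate self-dual cuspidal representations of $\GL_2$ over $F$, unramified at inert places, with $\pi_1\boxplus\pi_2$ regular algebraic. Counted with multiplicity, at most one automorphic representation of $U_4$ has base change $\pi_1\boxplus\pi_2$ and is spherical at the inert places. Whether one exists depends only on how the infinitesimal characters of $\pi_1$ and $\pi_2$ interlace.
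\end{enumerate}

\subsection{Taylor--Wiles primes for a normal direction}
Let $b\in H^1_T(W)$ be non-zero. It defines a lifting $r_b=(1+\epsilon_-b)\bar r$ over $k[\epsilon_-]/(\epsilon_-^2)$. Let $G_T$ act through $r_b$ on
\[
\g_b=\h\oplus\epsilon_-W\subset\mathfrak{gl}_4(k[\epsilon_-]).
\]
This is an extension of $\h$ by $W$, so $\h^*$ is a submodule of $\g_b^*$.

\begin{lemma}\label{L:socle}
Every non-zero submodule of $\g_b^*$ meets $\h^*$ non-trivially.
\end{lemma}

\begin{proof}
Dually, we must show that a submodule $U\subset\g_b$ which surjects onto $\h$ contains $\epsilon_-W$. Let $\Gamma$ be the absolute Galois group of $F\cdot\Q(W_0)$, which acts trivially on $\ad\bar r$. By Shapiro's lemma, (F1) and \textsc{(TW)}(a), we have $H^1(G_{F^+}/\Gamma,W)=0$. So $b(\Gamma)$ spans a non-zero submodule $W_1$ of $W$.

If $\gamma\in\Gamma$ and $u\in U$ has image $X\in\h$, then $\gamma u-u=\epsilon_-[b(\gamma),X]$. Hence $U\supset\epsilon_-[W_1,\h]$. The two summands of $W$ are irreducible and non-isomorphic, so $W_1$ contains one of them. That summand is spanned by its brackets with $\mathfrak{sl}_2\times\mathfrak{sl}_2$, and its bracket with $z$ is the other summand. Thus $[W_1,\h]=W$.
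\end{proof}

\begin{lemma}\label{L:tw}
Let $V=\g_b^*(1)$. For every non-zero $\xi\in H^1(G_T,V)$ there is $\sigma\in G_{F(\mu_{p^\infty})}$ such that $\bar r(\sigma)$ has four distinct eigenvalues and $\xi(\sigma)\notin(\sigma-1)V$.
\end{lemma}

\begin{proof}
Let $F_b$ be the extension of $F$ cut out by $\g_b$. It is a $p$-extension of $F\cdot\Q(W_0)$, so it does not contain $\mu_p$. Put $F_\infty=F_b(\mu_{p^\infty})$. The subgroup $\Gal(F_\infty/F_b)$ is central in $\Gal(F_\infty/F^+)$ and acts on $V$ by a non-trivial character. Therefore $H^1(\Gal(F_\infty/F^+),V)=0$, and $\xi(G_{F_\infty})$ spans a non-zero submodule $V'$ of $V$.

By Lemma \ref{L:socle}, $V'$ meets $\h^*(1)$. By \textsc{(TW)}(b), some $\sigma_0\in G_{F(\mu_p)}$ with four distinct eigenvalues fixes a non-zero vector of $V'$. Replace $\sigma_0$ by its prime-to-$p$ part. Then it fixes $\mu_{p^\infty}$ and acts semisimply on $V$, so $V'\not\subset(\sigma_0-1)V$. Choose $\gamma\in G_{F_\infty}$ with $\xi(\gamma)\notin(\sigma_0-1)V$. Since $\xi(\gamma\sigma_0)=\xi(\gamma)+\xi(\sigma_0)$, one of $\sigma_0$ and $\gamma\sigma_0$ has the required properties.
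\end{proof}

Now fix two non-zero classes $b_0,b_1\in H^1_T(W)$. By Lemma \ref{L:tw} and the Chebotarev density theorem, there are Taylor--Wiles sets $Q_n$ for $n\ge1$, all of the same size $s$, with the following properties. We have $q_v\equiv1\pmod{p^n}$ for $v\in Q_n$, and
\[
H^1(G_T,\g_b^*(1))\to\bigoplus_{v\in Q_n}H^1(F_v,\g_b^*(1))
\]
is injective for $b=b_0,b_1$.

Apply the Greenberg--Wiles formula to $\g_b$, with the zero condition at $T$ and no condition at $Q_n$. The dual Selmer group and both global $H^0$ terms vanish. The local terms are $4$ at each $v\in Q_n$, $-16$ at each $v\in T$, and $-6$ at each infinite place. Hence, for $b=b_0,b_1$,
\begin{equation}\label{E:count}
\dim\ker\Big(H^1(G_{T\cup Q_n},\g_b)\to\bigoplus_{v\in T}H^1(F_v,\g_b)\Big)=e:=4s-16|T|-6d .
\end{equation}

\subsection{The support of the patched module}
Let $S_\infty=\Lambda_F^\chi[[\mathbb Z_p^{4s}]]$, with augmentation ideal $\mathfrak a$, and choose surjections $\mathbb Z_p^{4s}\to\Delta_{Q_n}$. By (L1),
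\begin{equation}\label{E:dim}
\dim S_\infty=1+4d+4s=\dim L^\chi+e .
\end{equation}
The rings $R_{Q_n}^\chi$ have bounded embedding dimension. Fix a non-principal ultrafilter $\mathcal U$ on the positive integers, and use it to form
\[
R_\infty^\chi=\varprojlim_j\prod_{\mathcal U}R^\chi_{Q_n}/\m^j,\qquad M^\chi_\infty=\varprojlim_j\prod_{\mathcal U}M^\chi_{Q_n}/\m_{S_\infty}^j .
\]
We omit $\chi$ when it is fixed. The ring $R_\infty$ is a complete Noetherian local $L$-algebra with an involution, and $R_\infty/\mathfrak a=R_\emptyset$. Its even subring is an $S_\infty$-algebra which acts on the finite free $S_\infty$-module $M_\infty$, and $M_\infty/\mathfrak a=M_\emptyset$. Modulo $\varpi$, all of this is independent of $\chi$.

Let $A=A^\chi$ be the reduced quotient of $R_\infty$ whose spectrum is the inverse image of the support of $M_\infty$. The ring $R_\infty^+/\Ann M_\infty$ is finite and torsion-free over $S_\infty$. The map $\Spec R_\infty\to\Spec R^+_\infty$ is finite, and its fibres are the orbits of the involution. So $A$ is equidimensional of dimension $\dim S_\infty$.

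For a local ring $B$ with an ideal $J$, let
\[
\widetilde B=B[t,J/t]\subset B[t,t^{-1}]
\]
be the extended Rees algebra. Thus $\widetilde B[1/t]=B[t,t^{-1}]$, and $\widetilde B/t$ is the associated graded ring $\gr B$. For $R_\infty$ and its quotients we take $J$ to be the image of $I$. For $L$ and its quotients we take the image of $I_L$.

For an odd tangent vector $b$, a subscript $b$ denotes completion at the ideal generated by $t$, $\m_B$ and the elements $a/t-b(a)$, with $a$ in $I$ (respectively $I_L$). This ideal is either maximal or the unit ideal, and in the second case the completion is zero. The space $H^1_T(W)$ consists of the odd tangent vectors of $R_\infty$ which kill $I_L$. For such $b$ we obtain maps $\widetilde L_0\to\widetilde R_{\infty,b}\to\widetilde A_b$. We also put
\[
\Sigma=\Sym_{R_\infty/I}(I/I^2)\otimes_{\Sym_{L/I_L}(I_L/I_L^2)}\gr L .
\]
This ring surjects onto $\gr R_\infty$, and we define $\Sigma_b$ in the same way.

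\begin{lemma}\label{L:gen}
Let $b\in\{b_0,b_1\}$ and $X=(X_1,\dots,X_e)$. There are surjections
\[
\widetilde L_0[[X]]\to\widetilde R_{\infty,b}\quad\text{and}\quad(\gr L)_0[[X]]\to\Sigma_b
\]
which induce the same map to $(\gr R_\infty)_b$. They send $X_i$ to $a_i+a_i'/t-b(a_i')$, for elements $a_i\in R_\infty^+$ and $a_i'\in R_\infty^-$ whose reductions modulo $\varpi$ are independent of $\chi$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the quotient of $\Sym_{R_\infty/I}(I/I^2)$ by $\m_L$ in degree zero and $I_L$ in degree one. It is the fibre of $\Sigma$ over the origin of $\gr L$, it surjects onto the fibre of $\widetilde R_\infty$ over the origin of $\widetilde L$, and it is independent of $\chi$. So it suffices to show that the tangent space of $\Phi$ at $b$ has dimension at most $e$.

By \eqref{E:split}, a tangent vector is an equivariant homomorphism
\[
R_\infty\to k[\epsilon_+,\epsilon_-]/(\epsilon_+^2,\epsilon_-^2),
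\]
with $\epsilon_+$ even and $\epsilon_-$ odd, which kills $\m_L$ and reduces to $b$ modulo $\epsilon_+$. These homomorphisms factor through $R_\infty/\m^3$, which we may identify with $R_{Q_n}/\m^3$ for a suitable $n$. Each gives an equivariant lifting $(1+\epsilon_+\xi)r_b$, where $\xi$ is a cocycle of $G_{T\cup Q_n}$ with values in $\g_b$ which vanishes locally at $T$. By universality, the class of $\xi$ determines the homomorphism. Now apply \eqref{E:count}.
\end{proof}

For the rest of this section we assume:
\begin{description}
\item[\textsc{(Seed)}] For some type $\chi_1$, the class $b_1$ is the direction of a point $R_\emptyset^{\chi_1}\to\OO$ which lies in the support.
\end{description}

\begin{proposition}\label{P:full}
For every unipotent type, the maps $\widetilde R_{\infty,b_0}\to\widetilde A_{b_0}$ and $\Sigma_{b_0}\to(\gr A)_{b_0}$ have nilpotent kernel.
\end{proposition}

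\begin{proof}
Let $b\in\{b_0,b_1\}$. By Lemma \ref{L:gen}, $Y_b^\chi=\Spec\widetilde A^\chi_b$ is a closed subset of $\X^\chi=\Spec\widetilde L^\chi_0[[X]]$. By \eqref{E:dim} and Lemma \ref{L:rees}(1), it is a union of irreducible components, possibly empty. By Lemma \ref{L:rees}(2), the components of $\X^\chi$ are the sets
\[
\X(\q)=\Spec\widetilde{(L^\chi/\q)}_0[[X]],
\]
where $\q$ runs over the minimal primes of $L^\chi$. We use the notation $\X(\q)$ for any prime $\q$.

Let $\X^\circ\subset\X^\chi$ be the locus where $\varpi=0$ and $t\ne0$. For any $B$, the surjection $\widetilde B/\varpi\to\widetilde{(B/\varpi)_{\rm red}}$ has nilpotent kernel after inverting $t$, and the same holds for its completions. Taking $B=L^\chi$ and $B=A^\chi$, we see that $\X^\circ$ and its subset $Y_b^\chi\cap\X^\circ$ are independent of $\chi$.

\emph{Step 1: if $Y_b^\chi$ is non-empty for one type, then $Y_b^\chi=\X^\chi$ for every unipotent type.}
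Every component of $\X^\chi$ contains $\X(\m_L)=\Spec k[[t,X]]$, and hence meets $\X^\circ$. So $Y_b^\chi$ is non-empty for all types. For a generic type it equals $\X^\chi$, by (L2). Hence $Y_b^\chi\supset\X^\circ$ for all types.

Now let $\chi$ be unipotent and let $\q$ be a minimal prime of $L^\chi$. By (L3), there is a prime $\mathfrak p\supset(\q,\varpi)$ containing no other minimal prime. The generic point of $\X(\mathfrak p)$ belongs to $\X^\circ$ and lies over $\mathfrak p$, so $\X(\q)$ is the only component through it. Therefore $\X(\q)\subset Y_b^\chi$.

When the hypothesis of Step 1 holds, the map $\widetilde L_0[[X]]\to\widetilde A_b$ thus has nilpotent kernel, and so does its reduction modulo $t$. By Lemma \ref{L:gen}, both assertions of the proposition then hold with $b$ in place of $b_0$.

\emph{Step 2: passage from $b_1$ to $b_0$.}
The point in \textsc{(Seed)} factors through $A^{\chi_1}$. Extend it to $\widetilde A^{\chi_1}\to\OO$ by sending $t$ to the generator $t_0$ which defines its direction. This shows that $Y_{b_1}^{\chi_1}$ is non-empty.

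Let $\chi$ be unipotent, and let $\mathcal J$ be the kernel of $\Sigma\to\gr A$. By Step 1, $\mathcal J$ becomes nilpotent in $\Sigma_{b_1}$. The ring $\Sigma$ surjects onto the polynomial ring
\[
\Sym_k\big(I/(\m I+I_LR_\infty)\big),
\]
which is the coordinate ring of the affine space $H^1_T(W)$. This polynomial ring injects into its completion at $b_1$, which is a domain. So $\mathcal J$ maps to zero in it. Thus the whole of $H^1_T(W)$ lies in $\Spec\gr A$. In particular $Y^\chi_{b_0}$ is non-empty, and Step 1 applies to $b_0$.
\end{proof}

\subsection{Irreducible and reducible points}

\begin{proposition}\label{P:irr}
If $\chi$ is unipotent, every point $y:R^\chi_\emptyset\to V$ with direction $b_0$ lies in the support.
\end{proposition}

\begin{proof}
Sending $t$ to $t_0$ extends $y$ to a map $\widetilde R_{\infty,b_0}\to V$. By Proposition \ref{P:full}, it factors through $\widetilde A_{b_0}$. So $y$ lies in the support of $M_\infty$. Since $y$ kills $\mathfrak a$, it lies in the support of $M_\infty/\mathfrak a=M_\emptyset$.
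\end{proof}

\begin{proposition}\label{P:red}
Let $x:R/I\to\OO$ be a point of regular weight whose transfer to $F^+$ has unipotent type. There is no $x$-linear map $\beta:I/I^2\to\OO$ whose reduction modulo $\varpi$ restricts to $b_0$.
\end{proposition}

\begin{proof}
Suppose that $\beta$ exists. By \eqref{E:split}, it defines an equivariant deformation of $x$ to $\OO[\epsilon_-]$. We also write $x$ and $\beta$ for the transfers, and we work in the type of $x$. By Lemma \ref{L:pres}, the transfer of $x$ is attached to a sum $\pi_1\boxplus\pi_2$ of ordinary cuspidal representations as in (M). We prove three incompatible statements about the support $Z\subset\Spec R_\infty^+$ of $M_\infty$.

\emph{Step 1: $x$ lies on a component of $Z$ on which $I\cap R_\infty^+$ does not vanish.}
For $v\in T$ prime to $p$, purity gives $H^2(F_v,\ad x)=0$. For $v\mid p$, the weights of the four graded characters differ by at least $2$. So the flag is unique, and $H^2$ of its stabilizer in $\ad x$ vanishes. The completion of $L_v$ at $x$ therefore classifies all liftings of $x|_{G_{F_v}}$ in the first case, and all liftings with a flag in the second, and it is formally smooth; see \cite[\S1.3]{BLGGT} and \cite[\S3.2]{Ge}. Hence $L$ is regular at $x$, and $\beta$ satisfies the local conditions. We may thus regard $\beta$ as a map on the module $I/I^2$ of $R_\infty$.

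The fixed locus of an involution of a regular scheme of characteristic zero is regular. So $I_L$ is generated at $x$ by a regular sequence, and $\Sym(I_L/I_L^2)\to\gr L$ is an isomorphism at $x$. The pair $(x,\beta)$ therefore defines a homomorphism $\Sigma\to\OO$ which reduces to $b_0$. By Proposition \ref{P:full}, it factors through $\gr A=\widetilde A/t$. By Lemma \ref{L:rees}(1), it then factors through $\widetilde{A/\q}$ for a minimal prime $\q$ of $A$. As $\beta\ne0$, we have $I\not\subset\q$. The image of this component in $Z$ is as required.

In particular, $x$ lies in the support of $M_\emptyset$, so $\pi_1\boxplus\pi_2$ descends to $U_4$.

\emph{Step 2: only one component of $Z$ passes through $x$.}
Let $\widehat S$ be the completion of $S_\infty$ at the prime below $x$, and let $\widehat M$ be the completion of $M_\infty$ at $x$. Then $\widehat M$ is free over the domain $\widehat S$, and its fibre is dual to the generalized eigenspace of $x$ in a space of classical ordinary forms.

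Let $\cH'$ be the full Hecke algebra of our level at $v_1$ and at the places of $T$ prime to $p$. It acts on $M_\infty$ and commutes with $R^+_\infty$. The ordinary part of each local component above $p$ is a line \cite[\S5.1]{Ge}. So (M) shows that the fibre of $\widehat M$ is an absolutely irreducible $\cH'$-module. By Burnside's theorem and Nakayama's lemma, $\cH'\otimes\widehat S$ surjects onto $\mathrm{End}_{\widehat S}\widehat M$. Hence $R_\infty^+$ acts on $\widehat M$ through the centre $\widehat S$, and the annihilator of $\widehat M$ is prime.

\emph{Step 3: $x$ lies on a component of $Z$ on which $I\cap R_\infty^+$ vanishes.}
Form the Hida modules for $U_2$ attached to the two summands of $\bar r$, each twisted by $\varepsilon$. Let $M'_Q$ be their completed tensor product. Identify its weight algebra with $\Lambda^\chi_F$ by assigning the first and fourth graded characters to the first summand. As in Proposition \ref{P:hida}, $M'_Q$ is finite free over $\Lambda_F^\chi[\Delta_Q]$, and $R_Q^+$ acts on it through a reduced quotient of $R_Q/I$. Patching gives a module $M'_\infty$, finite free over $S_\infty$. Its support contains $x$, because $\pi_1$ and $\pi_2$ descend to $U_2$ \cite{La}. The components of this support have dimension $\dim S_\infty$, so it suffices to show that it lies in $Z$.

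The points of the support of $M'_Q$ whose weight is arithmetic for $U_4$ are dense. Each comes from a pair $(\pi_1',\pi_2')$ which interlaces in the same way as $(\pi_1,\pi_2)$. By Step 1 and (M), the sum $\pi_1'\boxplus\pi_2'$ descends to $U_4$. At split places the descent is parabolically induced from $\pi'_{1,v}\otimes\pi'_{2,v}$. It is therefore ordinary, has the required level, and contributes to $M_Q$. Hence the annihilator of $M_Q$ in $R_Q^+$ kills $M'_Q$.

For $a\in R_Q^+$, let $P_a$ be its characteristic polynomial on $M_Q$ over $\Lambda_F^\chi[\Delta_Q]$. By the Cayley--Hamilton theorem, $P_a(a)$ kills $M_Q$ and hence $M'_Q$. This identity passes to the patched modules. If $a\in R_\infty^+$ kills $M_\infty$, then $P_a$ is a power of the variable, so $a$ is nilpotent on $M'_\infty$. This proves Step 3.

Steps 1 and 3 contradict Step 2.
\end{proof}

\section{Proofs of main results}

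\subsection{Proof of Theorem \ref{T1}: rigidity}
Here we assume only \textsc{(Yos-Neb)} and \textsc{(Yos-disc)}. Let $m>0$ be the common multiplicity in Proposition \ref{P:mult}. For $h\in\cH$, let $P_h\in\Lambda[X]$ be its characteristic polynomial on $\mathbf S$. The remainder of $P_h$ on division by $(X-\lambda(h))^m$ vanishes at every admissible pair. These pairs are dense in $\Spec\II$, so
\begin{equation}\label{E:div}
(X-\lambda(h))^m\ \text{ divides }\ P_h\ \text{ in }\II[X].
\end{equation}

Let $x$ be the point $(f_0,g_0)$, which we may take to be $\OO$-valued, and let $\widehat\Lambda$ be the completion of $\Lambda$ at its weight. Hida families are \'etale over weight space at arithmetic points \cite[Corollary 1.4]{Hi86}. So the completion of $\II$ at $x$ is $\widehat\Lambda$, and we regard $\lambda$ as taking values there. The summand $\mathbf S_x$ of $\mathbf S\otimes\widehat\Lambda$ belonging to $x$ is free of rank $m$. The completion $\widehat\TT_x$ acts faithfully on it, and is reduced because $\TT$ is reduced and excellent.

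Suppose that $h$ separates $x$ from the other eigensystems of the same weight. Write $P_h=P_{h,x}P'$, where $P_{h,x}$ is the characteristic polynomial on $\mathbf S_x$. Then $P'(\lambda(h))$ is a unit of $\widehat\Lambda$, so \eqref{E:div} forces $P_{h,x}=(X-\lambda(h))^m$. Thus $h-\lambda(h)$ is nilpotent in $\widehat\TT_x$, and hence zero. Every element of $\cH$ is a difference of two separating elements. So $\widehat\TT_x=\widehat\Lambda$, which proves (1), and $\lambda$ induces an injection $\TT/\eta\to\II$.

For (2) it remains to compare fraction fields. Consider an automorphism of an algebraic closure of $\mathrm{Frac}\,\II$ which fixes $\TT/\eta$. It fixes the trace of $\rho_\hF\oplus\rho'_\hG$, so it permutes the two irreducible summands. Only $\rho_\hF$ has a constituent on which inertia at $p$ is trivial, so each summand is preserved. The automorphism also fixes $\Lambda$, $\lambda(U_{\mathcal P})$ and $\lambda(U_{\mathcal Q})$. It therefore fixes the Hecke eigenvalues of both $\hF$ and $\hG$, which generate $\mathrm{Frac}\,\II$. \qed

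\subsection{Proof of Theorem \ref{T3}: the deformation ring}
From now on the hypotheses of Theorem \ref{T2} hold. We first show that \textsc{(Seed)} can always be arranged.

\begin{lemma}\label{L:seed}
Let $y$ be a point of $R$ with values in $\OO$ or $k[[u]]$, and let $b\in H^1(G_S,W_0)$ be non-zero. There are $F$ and $T$ satisfying \textup{(F1)} and \textup{(F2)}, and a class $b_1\in H^1_T(W)$ satisfying \textsc{(Seed)}, such that the transfer of $y$ has unipotent type and $b$ restricts to a non-zero class $b_0\in H^1_T(W)$.
\end{lemma}

\begin{proof}
By \cite[Lemma 4.1.2]{CHT}, a totally real field has solvable totally real extensions with prescribed completions at finitely many places, linearly disjoint from any given finite extension. We enlarge CM fields by composing with such extensions. At each step we stay disjoint from $K_0$ and from the splitting fields of the cocycles already chosen, so that their classes remain non-zero.

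Choose a prime $\ell\notin S$ whose Frobenius in $K_0$ is complex conjugation. Then $\ell+1$ and the traces of Frobenius on $\rb_\hF$ and $\rb_\hG$ vanish in $k$. By level raising for ordinary forms on $\GL_2$ \cite{Di91}, there are ordinary eigenforms $f',g'$ which are special at $\ell$ and have the same residual representations, weights and determinants as $f_0,g_0$. (This also follows by the method of \cite{KW}. The ordinary deformation ring with the Steinberg condition at $\ell$ has dimension at least two and is finite over the weight algebra.)

Over a suitable extension of $K$, the transfer of their Yoshida parameter is attached to a regular algebraic ordinary sum $\pi_1\boxplus\pi_2$. We may assume that, at a place $w\mid\ell$, each $\pi_i$ is an unramified twist $\mathrm{St}(\xi_i)$ of the Steinberg representation, with $\xi_1\equiv\xi_2$ and $q_w\equiv1$ modulo $\varpi$.

We apply the theorem of Anastassiades--Thorne \cite[Theorems 1.1, 5.1]{AT}. Its hypotheses are that $\xi_1/\xi_2$ is congruent to $q_w^2$ on a uniformizer, and that the residual representation is not a twist of $1\oplus\varepsilon^{-1}\oplus\varepsilon^{-2}\oplus\varepsilon^{-3}$. Both hold here. Over a biquadratic extension, it gives an ordinary, regular algebraic, conjugate self-dual, cuspidal representation $\Pi$ of $\GL_4$ with the same residual representation, which is a twist of Steinberg at a place above $w$. The extension is needed only to split certain places and to fix a sign in the multiplicity formula \cite[Theorem 3.3]{AT}, so it can be chosen with our disjointness.

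The Galois representation of $\Pi$ is irreducible because of the Steinberg place. As in Proposition \ref{P:hida}, it gives a point of the deformation ring of $\bar r$ without local conditions. This point does not kill $I$, so it has a direction $b_1$.

Make one more extension, and let $T$ contain all places at which any of these data ramify. By choosing large enough completions, we arrange that (F1) and (F2) hold, that $b$ and $b_1$ are trivial at $T$, and that $\Pi$ and the transfer of $y$ have unipotent ramification away from $p$. Then $\Pi$ descends to $U_4$ \cite[Th\'eor\`eme 5.4]{La} and contributes to $M_\emptyset^{\chi_1}$ for a unipotent type $\chi_1$. This gives \textsc{(Seed)}.
\end{proof}

\emph{Finiteness.} Suppose that $R/\m_\Lambda R$ has positive dimension. After enlarging $k$, there is a non-constant map $y:R/\m_\Lambda R\to k[[u]]$. By Lemma \ref{L:pres}, $y(I)\ne0$. Apply Lemma \ref{L:seed} to $y$ and its direction. By Proposition \ref{P:irr}, the transfer $y_F$ lies in the support of $M_\emptyset^\chi$.

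The inertial characters of $y_F$ above $p$ are constant, so $y_F$ kills the maximal ideal of $\Lambda_F^\chi$. Since $M^\chi_\emptyset$ is finite over $\Lambda_F^\chi$, it follows that $y_F$ kills the maximal ideal of $(R_\emptyset^\chi)^+$. It then kills the square of every odd element, which contradicts $y_F(I)\ne0$. Hence $R$ is finite over $\Lambda$. By Lemma \ref{L:pres}, both $R$ and $R/I$ are complete intersections of dimension three, and so they are free over $\Lambda$.

\emph{Automorphy.} Let $x$ be a point of regular weight with $x(I)\ne0$. By Lemma \ref{L:seed} and Propositions \ref{P:irr} and \ref{P:hida}, its transfer to some $F$ is automorphic. The transfer has a direction, so it is irreducible by the argument of Lemma \ref{L:trace}(1). The twisting character $\theta_0\sqrt{\nu_0/\nu}$ is de Rham at $x$, because the weights of $\nu_0$ and $\nu$ are congruent modulo $p-1$. Untwisting and solvable descent \cite[Lemma 2.2.2]{BLGGT} show that $\rho_x$ is attached to a cuspidal representation of $\GL_4$ over $\Q$.

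\emph{Reducedness.} We show that $R$ is unramified over $\Lambda$ at every point $x$ of regular weight. A first-order deformation of $\rho_x$ with constant weight is ordinary, hence de Rham. By purity, it defines a class in the Bloch--Kato group $H^1_f(\Q,\mathfrak{gsp}_4)$. The centre of $\mathfrak{gsp}_4$ contributes nothing to this group.

Thorne \cite[Theorem A]{Th22} proves that $H^1_f(F^+,\ad r)=0$ if $r$ is attached to a regular algebraic polarizable cuspidal representation over a CM field $F$ and is irreducible over $F(\mu_{p^\infty})$. Suppose that $x(I)\ne0$. Its transfer is irreducible, and the two residual summands remain irreducible and non-isomorphic over $F(\mu_{p^\infty})$. By Clifford theory the transfer remains irreducible there. So Thorne's theorem applies, and the relative tangent space at $x$ is zero.

Suppose that $x(I)=0$. Thorne's theorem, applied to each summand, kills the even part of the relative tangent space. If the odd part were non-zero, there would be a surjective $x$-linear map $\beta:I/I^2\to\OO$. Applying Lemma \ref{L:seed} to $x$ and $\beta\bmod\varpi$ would then contradict Proposition \ref{P:red}.

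Thus the finite free $\Lambda$-algebra $R$ is \'etale above regular weights. It is therefore generically \'etale, and hence reduced.

\emph{The Hecke algebra.} The rule of \S\ref{S:hida} defines a map $\cH\to R^+$. It is surjective by Lemma \ref{L:trace}(3) and finiteness. Since $R$ is reduced, $\Ann_RI$ is the intersection of the minimal primes which do not contain $I$. By \cite[Theorem 2(1)]{HP}, the branches of $\TT^{\rm st}$ are exactly the branches of $\TT$ with irreducible Galois representation.

So $(R/\Ann_RI)^+$ and $\TT^{\rm st}$ are reduced quotients of $\cH$. In each, the points of regular weight with irreducible Galois representation are dense. It suffices to show that these two sets of points agree.

Such a point of $\TT^{\rm st}$ comes from $R$, by \S\ref{S:hida} and Lemma \ref{L:trace}(2). Conversely, such points of $R$ are automorphic on $\GL_4$. The traces of inertia at $\ell\in\Sigma_0$ are constant on each of the finitely many components of $R$. By Lemma \ref{L:descent}, there is $N_0$ such that all these points occur in $\TT$ when $N_0\mid N$. Being irreducible, they lie on $\TT^{\rm st}$. \qed

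\subsection{Proof of Theorem \ref{T2}: the congruence ideal and the Selmer group}
The ideal $\Ann_RI$ is stable under the involution, and $\lambda$ kills $R^-$. So Theorem \ref{T3} gives
\begin{equation}\label{E:C}
\CC=\lambda(R^+\cap\Ann_RI)\,\II=\lambda(\Ann_RI)\,\II .
\end{equation}
This ideal is non-zero, because $R$ is reduced and $\ker\lambda$ is a minimal prime containing $I$.

Write $R=P/\mathfrak c$ and $R/I=P/\mathfrak d$, with $P$ a power series ring over $\OO$. Both quotients are complete intersections of dimension three. So $\mathfrak c$ and $\mathfrak d$ are generated by regular sequences $(c_i)$ and $(d_j)$ of the same length. Write $c_i=\sum_ja_{ij}d_j$, and put $\delta=\det(a_{ij})$. Then $(\mathfrak c:\mathfrak d)=\mathfrak c+\delta P$ by \cite[Corollary 2.3.10]{BH}. In other words, $\Ann_RI=\delta R$.

On the other hand, $\mathfrak d/\mathfrak d^2$ is free over $R/I$ on the $d_j$. So the square matrix $(a_{ij})$ presents $I/I^2=\mathfrak d/(\mathfrak c+\mathfrak d^2)$. By Lemma \ref{L:sel} and \eqref{E:C},
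\[
\Fitt_\II(\Sel^\vee)=\lambda(\delta)\,\II=\CC .
\]
Localizing at height one primes gives the equality of divisors. Finally, $\CC=\II$ exactly when $\TT^{\rm st}=0$, and the Fitting ideal is $\II$ exactly when $\Sel=0$. \qed

\appendix
\section{Miscellaneous results}

\begin{lemma}\label{L:rees}
Let $B$ be a complete Noetherian local ring with residue field $k$, and let $J$ be a proper ideal.
\begin{enumerate}
\item The irreducible components of $\Spec\widetilde B$ are the $\Spec\widetilde{B/\q}$, for $\q$ a minimal prime of $B$. If $B$ is equidimensional of dimension $n$, then every non-zero completion $\widetilde B_b$ is equidimensional of dimension $n+1$.
\item If $B$ is a domain, then so is $\widetilde B_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion holds because $t$ is not a zero divisor and $\widetilde B[1/t]=B[t,t^{-1}]$. The domain $\widetilde{B/\q}$ is finitely generated of transcendence degree one over $B/\q$. By the dimension formula, its maximal ideals above $\m_B$ have height $n+1$. The completion of an excellent local domain is equidimensional.

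(2) Let $\mathfrak n$ be the homogeneous maximal ideal at which we complete. By excellence, it suffices to show that the normalization $B'$ of $\widetilde B$ has only one prime above $\mathfrak n$. The ring $B'$ is graded and finite over $\widetilde B$. Its part of degree zero is the normalization of $B$, which is local.

A prime above $\mathfrak n$ is minimal over $\mathfrak nB'$, so it is homogeneous. The quotient by it is a finite graded domain, and is therefore concentrated in degree zero. So the prime contains all homogeneous elements of non-zero degree, together with the maximal ideal in degree zero. This determines it.
\end{proof}

\begin{lemma}\label{L:big}
If $p\ge5$, $\det\rb_\hF=\det\rb_\hG$ and the image of $\rb$ contains $\SL_2(\mathbb F_p)\times\SL_2(\mathbb F_p)$, then \textsc{(TW)} holds.
\end{lemma}

\begin{proof}
This subgroup is perfect, so it lies in the image of $G_{\Q(\mu_{p^\infty})}$. It acts absolutely irreducibly on $W_0$, $\ad^0\rb_\hF$ and $\ad^0\rb_\hG$. A pair of elements with traces $0$ and $1$ gives (b). The element $(1,-1)$ acts on $W_0$ by $-1$, which gives the vanishing of $H^1$.

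By Dickson's classification, each projective image lies between $\mathrm{PSL}_2(\mathbb F_{q_i})$ and $\mathrm{PGL}_2(\mathbb F_{q_i})$ for some $q_i$. The normal closure of our subgroup in $\Gal(\Q(W_0)/\Q)$ contains $-1$ and maps onto the product of the two groups $\mathrm{PSL}_2(\mathbb F_{q_i})$. The kernel of the map to $\mathrm{PGL}_2\times\mathrm{PGL}_2$ is $\{\pm1\}$. So the abelianization of $\Gal(\Q(W_0)/\Q)$ is killed by $2$, and $\mu_p\not\subset\Q(W_0)$.
\end{proof}

\begin{thebibliography}{BLGGT}
\bibitem[AK]{AK} M.~Agarwal, K.~Klosin, \emph{Yoshida lifts and the Bloch--Kato conjecture for the convolution $L$-function}, J. Number Theory 133 (2013).
\bibitem[ANT]{ANT} P.~Allen, J.~Newton, J.~Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compos. Math. 156 (2020).
\bibitem[AT]{AT} C.~Anastassiades, J.~Thorne, \emph{Raising the level of automorphic representations of $\GL_{2n}$ of unitary type}, J. Inst. Math. Jussieu 21 (2022); arXiv:1912.11267.
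\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BLGHT]{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris, R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).
\bibitem[BC09]{BC} J.~Bella\"iche, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BC11]{BC11} J.~Bella\"iche, G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem[BK]{BK} T.~Berger, K.~Klosin, \emph{On deformation rings of residually reducible Galois representations and $R=T$ theorems}, Math. Ann. 355 (2013).
\bibitem[BDS]{BDS} S.~B\"ocherer, N.~Dummigan, R.~Schulze-Pillot, \emph{Yoshida lifts and Selmer groups}, J. Math. Soc. Japan 64 (2012).
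\bibitem[BH]{BH} W.~Bruns, J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge Univ. Press, 1993.
\bibitem[Ch]{Ch} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'ENS 44 (2011).
\bibitem[CHT]{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[DP]{DP} S.~Deo, B.~Palvannan, \emph{A minimal modularity lifting theorem for Siegel modular forms}, arXiv:2607.13100.
\bibitem[Di91]{Di91} F.~Diamond, \emph{Congruence primes for cusp forms of weight $k\ge2$}, Ast\'erisque 196--197 (1991).
\bibitem[Di96]{Di96} F.~Diamond, \emph{On deformation rings and Hecke rings}, Ann. of Math. 144 (1996).
\bibitem[DT]{DT} A.~Dotto, J.~Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[FO]{FO} O.~Fouquet, T.~Ochiai, \emph{Control theorems for Selmer groups of nearly ordinary deformations}, J. reine angew. Math. 666 (2012).
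\bibitem[GT]{GT} W.~T.~Gan, S.~Takeda, \emph{The local Langlands conjecture for $\GSp(4)$}, Ann. of Math. 173 (2011).
\bibitem[GeT]{GeT} T.~Gee, O.~Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\mathrm{Sp}_4$}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[Ge]{Ge} D.~Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).
\bibitem[Hi86]{Hi86} H.~Hida, \emph{Galois representations into $\GL_2(\mathbb Z_p[[X]])$ attached to ordinary cusp forms}, Invent. Math. 85 (1986).
\bibitem[Hi06]{Hi06} H.~Hida, \emph{Anticyclotomic main conjectures}, Doc. Math., Extra Vol. Coates (2006).
\bibitem[HT]{HT} H.~Hida, J.~Tilouine, \emph{On the anticyclotomic main conjecture for CM fields}, Invent. Math. 117 (1994).
\bibitem[HP]{HP} M.-L.~Hsieh, B.~Palvannan, \emph{On the congruence ideal associated to $p$-adic families of Yoshida lifts}, arXiv:2505.09975.
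\bibitem[KMSW]{KMSW} T.~Kaletha, A.~M\'inguez, S.~W.~Shin, P.-J.~White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[KT]{KT} C.~Khare, J.~Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
\bibitem[KW]{KW} C.~Khare, J.-P.~Wintenberger, \emph{Serre's modularity conjecture (II)}, Invent. Math. 178 (2009).
\bibitem[La]{La} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, Int. Press, 2011.
\bibitem[LO]{LO} F.~Lemma, T.~Ochiai, \emph{Endoscopic congruences modulo adjoint $L$-values for $\GSp(4)$}, arXiv:1806.02135.
\bibitem[RS]{RS} B.~Roberts, R.~Schmidt, \emph{Local newforms for $\GSp(4)$}, Lecture Notes in Math. 1918, 2007.
\bibitem[Sc]{Sc} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
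\bibitem[SW]{SW} C.~Skinner, A.~Wiles, \emph{Nearly ordinary deformations of irreducible residual representations}, Ann. Fac. Sci. Toulouse 10 (2001).
\bibitem[Ta]{Ta} R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. II}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Th15]{Th15} J.~Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Th22]{Th22} J.~Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).
\bibitem[Ti]{Ti} J.~Tilouine, \emph{Deformations of Galois representations and Hecke algebras}, Narosa, 1996.
\bibitem[We]{We} R.~Weissauer, \emph{Endoscopy for $\GSp(4)$ and the cohomology of Siegel modular threefolds}, Lecture Notes in Math. 1968, 2009.
\bibitem[Wi]{Wi} A.~Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).
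\end{thebibliography}
\end{document}
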